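\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\dbar}
\newcommand{\zb}{{\bar\zeta}}
\newcommand{\ycal}{\mathcal{Y}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\title[Negative curvature of random hypersurfaces]{Negative holomorphic sectional curvature of random hypersurfaces and their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
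We prove that, with probability tending to one, the zero divisor of a Gaussian section of a high power of a positive line bundle carries a K\"ahler metric of negative holomorphic sectional curvature, and its complement carries a complete one. In particular, in every dimension, this holds for all but a proportion $e^{-d^c}$ of the projective hypersurfaces of large degree $d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be a positive line bundle over a compact connected complex manifold $M$ of dimension $m\geq 2$, and let $h$ be a Hermitian metric on $L$ of positive curvature. If a local frame has $|e|_h^2=e^{-\phi}$, then $\omega=\frac i2\ddbar\phi$ is a K\"ahler form, for which $|v|_\omega^2=\sum\phi_{a\bar b}v_a\bar v_b$. We give $H^0(M,L^k)$ the norm
\[
\|s\|^2=\frac{k^m}{\pi^m}\int_M|s|_h^2\,\frac{\omega^m}{m!}.
\]
The Gaussian random section is $s=\sum a_jS_j$, where $\{S_j\}$ is an orthonormal basis and the $a_j$ are independent standard complex Gaussians. Its zero divisor is denoted by $Z_s$. We write $H(v)=R(v,\bar v,v,\bar v)/|v|^4$ for the holomorphic sectional curvature of a K\"ahler metric.

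A general hypersurface of large degree is Kobayashi hyperbolic, and so is its complement \cite{Siu,Brotbek,BD}. The classical reason for a compact manifold to be hyperbolic is a metric with $H<0$. This is a strictly stronger condition, by examples of Demailly \cite{Demailly}; see \cite{Diverio,BG} for the comparison of the two notions. The question we address is whether hypersurfaces of large degree satisfy the stronger condition. Our main result is that most of them do, with a K\"ahler metric.

\begin{theo}\label{main1}
There is $\gamma\in(0,1]$, depending only on $m$, with the following property. Let $k$ be sufficiently large in terms of $(M,L,h)$, and let
\begin{equation}\label{range}
(\log k)^{2/\gamma}\leq \ell\leq k^{1/100}.
\end{equation}
Then, with probability at least $1-e^{-\ell^\gamma/2}$, the divisor $Z_s$ is smooth and there is a K\"ahler form $\omega_s\in[\omega]$ on $M$ such that $|\omega_s-\omega|_\omega\leq 1/\ell$ and the restriction of $\omega_s$ to $Z_s$ satisfies
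\[
H\leq -k\,\ell^{-29}.
\]
\end{theo}

For the complement we have

\begin{theo}\label{main2}
On the same event, $M\setminus Z_s$ carries a complete K\"ahler metric $\omega_s'\geq\omega/2$ with $H\leq -k\,\ell^{-29}$.
\end{theo}

The smallest choice of $\ell$ gives $H\leq -k/(\log k)^{C}$ with probability $1-O(k^{-N})$ for every $N$. The largest choice gives the smallest exceptional set. Some exceptional set is needed, since Fermat hypersurfaces of dimension at least two contain lines. We make no assertion about a Zariski open set of divisors, and the proof gives no explicit threshold for $k$.

The closest earlier results concern the metric induced by $\omega$, in high codimension. Using Donaldson--Auroux theory, Mohsen \cite{Mohsen} constructed complete intersections with $H<0$ whose codimension is at least twice their dimension. Ancona and Gayet \cite{AG} studied random submanifolds whose codimension is at least their dimension, and showed that $H<0$ on a part whose expected proportion of the volume tends to one. For a hypersurface of dimension at least two in $\CP^m$ the induced metric never works. The second fundamental form has a null direction at every point, and in that direction $H$ equals the positive ambient curvature. We know of no such hypersurface in the literature that has been shown to carry a K\"ahler metric with $H<0$. Theorem \ref{main1} gives negativity in codimension one, at every point and in every direction, for most divisors.

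So the metric has to be changed. At the scale $k^{-1/2}$ the ambient space is nearly flat, and we need a potential $\psi$ whose derivative $\partial_v^2\dbar_v^2\psi$ is positive in all the null directions $v$. (A perturbation of the potential is also used in \cite{Nonpos}, to make $H$ negative on manifolds of general type that already have nonpositive sectional curvature.) We construct $\psi$ by induction on the dimension. The result for hyperplane sections provides potentials that control the directions close to a given hyperplane. Adding a large peak section to the random field opens a hole in its zero set. A radial potential around this hole, corrected along the tangent hyperplanes of the spheres, then has the required sign out to infinity. Holes have positive probability, and a zero--one law and a multiscale argument finish the induction.

Some of the tools are borrowed. Adding a fixed peak to a Gaussian field is the barrier method of Nazarov--Sodin \cite{NS1}; see also Gayet--Welschinger \cite{GW}. Approximation by independent fields goes back to \cite{NS2}, and the induction on scales follows the pattern of Fr\"ohlich--Spencer \cite{FS}. The flat model is the scaling limit of Bleher--Shiffman--Zelditch \cite{BSZ}, which we reach through Tian's peak sections \cite{Tian}.

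In projective space, Theorems \ref{main1} and \ref{main2} give

\begin{cor}\label{cor1}
For each $m\geq2$ there is $c>0$ such that, for all large $d$, every hypersurface of degree $d$ in $\CP^m$ outside a set of normalized Fubini--Study volume at most $e^{-d^c}$ is smooth and carries a K\"ahler metric with $H<0$, and its complement carries a complete K\"ahler metric with $H\leq-1$. For $m\geq 3$ these hypersurfaces are simply connected and have no nonzero symmetric differentials of positive degree.
\end{cor}

The restrictions on the codimension also disappear for complete intersections.

\begin{cor}\label{cor2}
Fix $1\leq r<m$, and for each $k$ choose $r$ independent Gaussian sections of $L^k$. Almost surely, for all large $k$, their common zero set is smooth and carries a K\"ahler metric with $H\leq -k/(\log k)^{C}$, where $C$ depends only on $m$.
\end{cor}

The paper is organized as follows. Section \ref{flat} introduces the flat model and states Theorem \ref{model}, on which everything rests. That theorem is proved in Sections \ref{hole} and \ref{scales}. Section \ref{general} transfers it to $M$ and proves Theorem \ref{main1}. Section \ref{near} proves Theorem \ref{main2} and the two corollaries.

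\section{Complex Euclidean space and its Gaussian field}\label{flat}

In Sections \ref{flat}--\ref{scales} we work in $\C^n$, $n\geq1$, with $\langle w,x\rangle=\sum w_a\bar x_a$. The letter $v$ denotes a unit vector, $B(y,r)$ is an open ball, and $c,C$ are positive constants depending only on $n$ unless we say otherwise. For a holomorphic function $F$ put
\begin{gather*}
F_x(w)=F(x+w)e^{-\langle w,x\rangle-|x|^2/2},\qquad
\|F\|_U=\sup_{x\in U}|F(x)|e^{-|x|^2/2},\\
j_F(x,v)=\sum_{a=0}^2\Big|\frac{d^a}{d\zeta^a}\Big|_{\zeta=0}F_x(\zeta v)\Big|.
\end{gather*}
Thus $j_F(x,v)$ is a seminorm in $F$. It is zero exactly when $F$ vanishes to order at least three at $x$ along the line with direction $v$.

We have $|F_x(w)|e^{-|w|^2/2}=|F(x+w)|e^{-|x+w|^2/2}$, and $(F_y)_x$ is a unimodular multiple of $F_{x+y}$. Hence $j_{F_y}(x,v)=j_F(x+y,v)$. Cauchy's estimates give, for $|x-x'|\leq1/2$,
\begin{align}
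j_F(x,v)+|dF_x(0)|&\leq C\|F\|_{B(x,1)},\label{cauchy}\\
|j_F(x,v)-j_F(x',v')|&\leq C(|x-x'|+|v-v'|)\|F\|_{B(x,2)}.\label{lip}
\end{align}

The standard Gaussian entire function is
\[
f(z)=\sum_\alpha a_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad \E f(z)\overline{f(w)}=e^{\langle z,w\rangle}.
\]
Its law is invariant under unitary maps and under $f\mapsto f_y$. Its restriction to $\C^{n-1}$ is again standard.

\begin{lem}\label{sup}
Let $r\geq1$, and let $g$ be a centered complex Gaussian holomorphic function on $B(y,r+2)$ with $\E|g(x)|^2e^{-|x|^2}\leq V$. Then
\[
\Prob\big(\|g\|_{B(y,r)}>u\big)\leq Cr^{2n}e^{-cu^2/V}.
\]
\end{lem}
\begin{proof}
For $x_0\in B(y,r)$ let $I$ be the average of $|g|^2e^{-|x|^2}$ over $B(x_0,2)$. The mean value inequality for the functions $g_x$ gives $\|g\|^2_{B(x_0,1)}\leq CI$. Jensen's inequality gives $\E e^{I/(2V)}\leq2$. Now cover $B(y,r)$ by $Cr^{2n}$ unit balls.
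\end{proof}

For a smooth real function $\psi$ and any vector $w$ we put
\[
D_w\psi(x)=\partial_\zeta^2\partial_\zb^2\,\psi(x+\zeta w)\big|_{\zeta=0}.
\]
Direct differentiation gives
\begin{equation}\label{radial}
D_v\big[\Phi(|x|^2)\big]=\Phi''''\,|\langle v,x\rangle|^4+4\Phi'''\,|\langle v,x\rangle|^2+2\Phi''.
\end{equation}
All the potentials below are real valued.

\begin{defn}
We say that $F$ is \emph{$(\ell,\epsilon,\delta,K)$-good at $y$} if there is $\psi\in C_c^\infty(B(y,3\ell))$ with $\|\psi\|_{C^4}\leq K$ such that
\[
D_v\psi(x)\geq\one_{B(y,\ell)}(x)-\epsilon\qquad\text{whenever } j_F(x,v)<\delta.
\]
\end{defn}

This involves $F$ only on $B(y,3\ell)$. It is stable in the following sense:
\begin{equation}\label{stable}
\parbox{0.8\textwidth}{if $F$ is $(\ell,\epsilon,\delta,K)$-good at $y$ and $j_{F-F'}\leq\delta'<\delta$ over $B(y,3\ell)$, then $F'$ is $(\ell,\epsilon,\delta-\delta',K)$-good at $y$.}
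\end{equation}
Events defined by the existence of such a potential are projections of Borel sets, so they are measurable.

\begin{theo}\label{model}
For every $n\geq1$ and $\epsilon>0$ there are $\delta,\gamma\in(0,1]$ such that, for all large $\ell$,
\[
\Prob\big(f\text{ is }(\ell,\epsilon,\delta,\ell^5)\text{-good at }0\big)\geq1-e^{-\ell^\gamma}.
\]
\end{theo}

The proof is by induction. From here to the end of Section \ref{scales} we fix $n\geq 1$ and, if $n\geq2$, assume Theorem \ref{model} in dimension $n-1$. The hypothesis is used only in the next lemma.

\begin{lem}\label{slices}
For every $\epsilon\in(0,1)$ there are $\delta,\gamma\in(0,1]$ such that the following holds for all large $\ell$, all $y\in\C^n$ and all unit vectors $\xi$. With probability at least $1-e^{-\ell^\gamma}$ there is $\phi\in C_c^\infty(B(y,4\ell))$ with
\[
D_v\phi(x)\geq\one_{B(y,\ell)}(x)-\epsilon-\ell^{46}|\langle v,\xi\rangle|^4\qquad\text{whenever } j_f(x,v)<\delta.
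\]
\end{lem}
\begin{proof}
If $n=1$, take $\phi=0$. Otherwise we may assume $y=0$ and $\xi=(0,\dots,0,1)$. Write $x=(x',z)$, $v=(v',v_n)$ and $\tau=|v_n|$. Let $\delta_1,\gamma_1$ be given by Theorem \ref{model} in dimension $n-1$ for $\epsilon/100$, and put $\delta=\delta_1/2$, $\gamma=\gamma_1/2$.

Let $a$ run over the $O(\ell^6)$ points of $\ell^{-2}\Z[i]$ with $|a|\leq\ell+\ell^{-2}$. Each $f^a(x')=f_{(0,a)}(x',0)$ is a standard Gaussian entire function on $\C^{n-1}$. So, with probability at least $1-e^{-\ell^\gamma}$, we have $\|f\|_{B(0,5\ell)}\leq\ell$ and every $f^a$ is $(\ell,\epsilon/100,\delta_1,\ell^5)$-good at $0$, with a potential $\psi_a$. Choose a smooth $\chi:\C\to[0,1]$, equal to $1$ on $|z|\leq 1$ and supported in $|z|<2$, and set
\[
\phi(x)=2\sum_a\psi_a(x')\,\chi\big(\ell^2(z-a)\big).
\]
Then $\phi$ is supported in $B(0,4\ell)$. At most $25$ cutoffs are nonzero near any point, and one of them equals $1$ if $|z|\leq\ell$.

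Always $|D_v\phi|\leq C\ell^{13}$. If $\tau\geq\ell^{-8}$, then $\ell^{46}\tau^4\geq\ell^{14}$ and we are done. If $\tau<\ell^{-8}$, each derivative that falls on a cutoff contributes a factor $O(\ell^{-6})$, so
\[
D_v\phi(x)=2\sum_a\chi\big(\ell^2(z-a)\big)D_{v'}\psi_a(x')+O(1/\ell).
\]
Suppose that $j_f(x,v)<\delta$, $|x'|<3\ell$ and $|z-a|<2\ell^{-2}$. By \eqref{lip},
\[
j_{f^a}\Big(x',\frac{v'}{|v'|}\Big)=j_f\Big((x',a),\Big(\frac{v'}{|v'|},0\Big)\Big)\leq\delta+C/\ell<\delta_1.
\]
Therefore
\[
D_v\phi(x)\geq2|v'|^4\big(\one_{B(0,\ell)}(x)-\epsilon/4\big)-C/\ell\geq\one_{B(0,\ell)}(x)-\epsilon .\qedhere
\]
\end{proof}

\section{Calculations near a hole}\label{hole}

The aim of this section is a qualitative form of Theorem \ref{model}.

\begin{prop}\label{qual}
There is $\delta>0$ such that, almost surely, $F=f$ has the following property.
\begin{itemize}
\item[(P)] For all $\nu>1$, all $\epsilon>0$ and all sufficiently large integers $\ell$, there is $\psi\in C_c^\infty(B(0,\nu\ell))$ with $D_v\psi(x)\geq\one_{B(0,\ell)}(x)-\epsilon$ whenever $j_F(x,v)<\delta$.
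\end{itemize}
\end{prop}

We begin with a radial potential outside a ball of radius $R\geq1$. For $r=|x|>R$ put
\[
G(r)=(r-R)^{-1/2}e^{-\sqrt r},\qquad
\Psi_R(x)=\int_{r^2}^\infty(\rho-r^2)\,G(\sqrt\rho)\,d\rho .
\]
Let $\tau=|\langle v,x\rangle|/r$ be the radial component of $v$, and let
\[
\Omega=\{x:\ r-R>\sqrt r/4\}.
\]
The point of the next lemma is that, in the thick shell between the ball and $\Omega$, the potential has the right sign in \emph{all} directions.

\begin{lem}\label{shell}
For $r>R$ and every $v$,
\[
D_v\Psi_R(x)\geq G(r)\Big(\frac{r\tau^4}{3200}+\frac17-7\cdot\one_\Omega(x)\Big).
\]
\end{lem}
\begin{proof}
Put $u=r-R$ and $\beta=-G'/G=\frac1{2u}+\frac1{2\sqrt r}$. Then
\[
G''/G=\beta^2-\beta'\geq\beta^2+\frac1{2u^2}=\beta^2\Big(1+\frac2{(1+u/\sqrt r)^2}\Big).
\]
We have $\Psi_R=\Phi(r^2)$ with $\Phi''=G$, $\Phi'''=G'/(2r)$ and $\Phi''''\geq G''/(4r^2)$. With $T=\beta r\tau^2$, formula \eqref{radial} gives
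\[
\frac{D_v\Psi_R}{G}\geq\Big(1+\frac2{(1+u/\sqrt r)^2}\Big)\frac{T^2}4-2T+2 .
\]
Since $T\geq\sqrt r\,\tau^2/2$, the right side is always at least
\[
T^2/4-2T+2\geq T^2/8-6\geq r\tau^4/32-6 .
\]
This proves the claim on $\Omega$. Outside $\Omega$ the right side is also at least $\frac9{16}T^2-2T+2\geq\frac29$. Averaging the two bounds with weights $\frac1{100}$ and $\frac{99}{100}$ proves the claim there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{qual}]
\emph{Step 1: the corrections.}
Put $\ell_y=|y|^{1/100}$. Choose a maximal set $\ycal\subset\{|y|\geq1\}$ for which the balls $B(y,\ell_y/4)$ are disjoint. As $\ell_y$ is $\frac1{100}$-Lipschitz there, the balls $B(y,\ell_y)$ cover $\{|x|\geq1\}$. By comparison of volumes, $\ycal$ has $O(r^{2n})$ points in $B(0,r)$, and every point lies in at most $n_0=n_0(n)$ of the balls $B(y,4\ell_y)$. Let $\delta_1,\gamma_1$ be given by Lemma \ref{slices} for $\epsilon_0=1/(1000n_0)$, and put $\delta=\delta_1/2$.

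Let $\ycal_R$ be the set of $y\in\ycal$ for which $B(y,\ell_y)$ meets $\Omega$. Take $R$ large. For $y\in\ycal_R$ and $x\in B(y,4\ell_y)$ we have $\ell_y\leq2r^{1/100}$, and hence
\begin{equation}\label{slow}
r-R\geq\frac{\sqrt r}5,\qquad \frac12\leq\frac{G(|y|)}{G(r)}\leq2,\qquad
\ell_y^{46}\Big|\Big\langle v,\frac y{|y|}\Big\rangle\Big|^4\leq C\sqrt r\,\tau^4+\frac Cr .
\end{equation}
The second statement holds because $|G'/G|\leq3/\sqrt r$ on this ball. The third holds because $\big|y/|y|-x/r\big|\leq Cr^{-99/100}$.

Let $E$ be the event that $\|f\|_{B(0,R+2)}\leq R$ and that, for every $y\in\ycal_R$, there is a potential $\phi_y$ as in Lemma \ref{slices} with $\ell=\ell_y$ and $\xi=y/|y|$. The sum $\sum_{y\in\ycal_R}e^{-\ell_y^{\gamma_1}}$ tends to $0$ as $R\to\infty$. Together with Lemma \ref{sup}, this gives $\Prob(E)\geq1/2$ for large $R$.

\emph{Step 2: the hole.}
The constant function is the peak section at the origin. On $E$, consider
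\[
F=f+A,\qquad A=2Re^{(R+2)^2/2}.
\]
On $B(0,R+2)$ we have $|F|e^{-|x|^2/2}\geq R$, so $j_F\geq1$ there. On the balls $B(y,4\ell_y)$, $y\in\ycal_R$, we have $r\geq R+4$. There \eqref{cauchy} gives $j_A\leq CRe^{-R}\leq\delta$, so $j_F<\delta$ implies $j_f<\delta_1$.

Define the locally finite sum
\[
\psi_\infty=\Psi_R+14\sum_{y\in\ycal_R}G(|y|)\,\phi_y .
\]
Suppose that $j_F(x,v)<\delta$. Then $r\geq R+2$. Lemma \ref{slices} and \eqref{slow} show that $D_v$ of the second term is at least
\[
G(r)\Big(7\cdot\one_\Omega(x)-28n_0\epsilon_0-C\sqrt r\,\tau^4-C/r\Big).
\]
Add the bound of Lemma \ref{shell}. Since $\frac17-\frac{28}{1000}>\frac1{10}$, we obtain for large $R$
\begin{equation}\label{infty}
D_v\psi_\infty(x)\geq G(r)/10\qquad\text{whenever } j_F(x,v)<\delta .
\end{equation}
We now fix such an $R$.

\emph{Step 3: truncation.}
Given $\nu>1$, choose $1<\nu_1<\nu_2<\nu$. Let $\theta$ be a cutoff that equals $1$ for $R+2\leq r\leq\nu_2\ell$ and vanishes for $r\leq R+1$ and for $r\geq\nu_2\ell+1$, with derivatives bounded independently of $\ell$. Put
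\[
\psi=\theta\,\Psi_R+14\sum_{y\in\ycal_R,\ |y|\leq\nu_2\ell}G(|y|)\,\phi_y .
\]
For large $\ell$, the function $\psi$ is supported in $B(0,\nu\ell)$ and equals $\psi_\infty$ for $R+2\leq r\leq\nu_1\ell$.

Let $j_F(x,v)<\delta$. By \eqref{infty}, $D_v\psi(x)$ is at least $G(\ell)/10$ for $r<\ell$, and it is nonnegative for $r\leq\nu_1\ell$. For $r>\nu_1\ell$, the derivatives of $\Psi_R$ of order at most four are $O(r^Ce^{-\sqrt r})$, and $D_v\phi_y(x)\geq-1-\ell_y^{46}$. So there
\[
D_v\psi(x)\geq-\ell^Ce^{-\sqrt{\nu_1\ell}}=-o(G(\ell)).
\]
The potentials $10\psi/G(\ell)$ show that $f+A$ has property (P) on $E$. Only one Gaussian coefficient has been shifted, so the laws of $f+A$ and $f$ are equivalent. Hence $f$ has (P) with positive probability.

\emph{Step 4: a zero--one law.}
Since $\nu>1$ is arbitrary, (P) is invariant under $F\mapsto F_y$. Moreover
\[
\E f_y(z)\overline{f(w)}=e^{\langle z+y,w\rangle-\langle z,y\rangle-|y|^2/2}.
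\]
Thus any finite set of Taylor coefficients of $f_y$ becomes independent of any finite set of coefficients of $f$ as $y\to\infty$, in the sense of total variation. Approximating (P) by events that depend on finitely many coefficients, we find that its probability equals its own square. So it is $1$.
\end{proof}

\section{From one scale to all scales}\label{scales}

Good balls can be assembled into a larger good ball, even if one cluster of them is missing. The gap is filled by the potential $|x|^4/4$, for which $D_v=1$ in every direction.

\begin{lem}\label{assemble}
There are $C_0\geq1$ and $\epsilon_*>0$, depending only on $n$, such that for every $\epsilon\in(0,\epsilon_*]$ and every sufficiently large $\Lambda$ the following holds. Let $\ell\geq1$, $\ell'\geq\Lambda\ell$, and
\[
\Gamma=\frac{\ell}{\sqrt{2n}}\,\Z^{2n}\cap B(0,2\ell').
\]
Suppose that any two points of $\Gamma$ at which $F$ is not $(\ell,\epsilon,\delta,K)$-good are at distance less than $10\ell$. Then $F$ is $(\ell',\epsilon,\delta,C_0(K+\ell^4))$-good at $0$.
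\end{lem}
\begin{proof}
Choose $y_0\in\Gamma$ so that $F$ is good at every $y\in\Gamma\setminus B(y_0,10\ell)$, with potential $\psi_y$. Put
\[
w(x)=\exp\big(-\max(|x|-\ell',0)/\ell\big),\qquad U=B(0,2\ell'-\ell).
\]
The function $\log w$ is $1/\ell$-Lipschitz. Every point of $U$ is within $\ell/2$ of $\Gamma$, and every point lies in at most $n_1=n_1(n)$ of the balls $B(y,3\ell)$. So $\psi_1=\sum w(y)\psi_y$ satisfies
\[
D_v\psi_1(x)\geq w(x)\big(e^{-1}\one_{U\setminus B(y_0,11\ell)}(x)-n_1e^3\epsilon\big)\qquad\text{when } j_F(x,v)<\delta .
\]

Fix $\theta\in C_c^\infty(B(0,12))$ equal to $|x|^4/4$ on $B(0,11)$. Put $c_0=e^{-14}/\sup|D_v\theta|$, $c_1=e^{-11}c_0$, and
\[
\psi_2(x)=c_0\,w(y_0)\,\ell^4\,\theta\big((x-y_0)/\ell\big).
\]
Then $D_v\psi_2\geq c_1w$ on $B(y_0,11\ell)$, and $D_v\psi_2\geq-e^{-2}w$ everywhere. Note that $c_1\leq e^{-1}-e^{-2}$.

Take $\epsilon_*=c_1/(2n_1e^3)$. When $j_F(x,v)<\delta$, we get $D_v(\psi_1+\psi_2)\geq c_1w/2$ on $U$, and $D_v(\psi_1+\psi_2)\geq-w\geq-e^{1-\Lambda}$ outside $U$. If $\Lambda\geq12$ and $2e^{1-\Lambda}\leq c_1\epsilon$, then $2(\psi_1+\psi_2)/c_1$ is the required potential.
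\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
We may assume $\epsilon\leq\epsilon_*$. Fix $\Lambda$ as in Lemma \ref{assemble}, with $\Lambda^4\geq2C_0$. Let $\delta_0\leq1$ be the constant of Proposition \ref{qual}. For an integer $\ell_0$ and a number $K_0\geq\ell_0^4$, to be chosen, put
\[
\ell_j=\Lambda^j\ell_0,\qquad K_j=\Lambda^{4j}K_0,\qquad\delta_{j+1}=\delta_j-2e^{-\ell_j}.
\]
Then $C_0(K_j+\ell_j^4)\leq K_{j+1}$, and $\delta_j\geq\delta_0/2$ if $\ell_0$ is large. Let $p_j$ be the probability that $f$ is not $(\ell_j,\epsilon,\delta_j,K_j)$-good at a given point. It does not depend on the point.

With $W$ a complex white noise on $\C^n$, we can realize $f$ as
\[
f(z)=\pi^{-n/2}\int_{\C^n}e^{\langle z,w\rangle-|w|^2/2}\,dW(w).
\]
Let $f^{(y)}$ be the same integral over $B(y,5\ell_j)$. For $x\in B(y,4\ell_j)$,
\[
\E|f(x)-f^{(y)}(x)|^2e^{-|x|^2}=\pi^{-n}\int_{|w-y|\geq5\ell_j}e^{-|w-x|^2}dw\leq Ce^{-\ell_j^2/2}.
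\]
By Lemma \ref{sup} and \eqref{cauchy}, we have $j_{f-f^{(y)}}\leq e^{-\ell_j}$ over $B(y,3\ell_j)$, except with probability $e^{-\ell_j}$.

If $|y-y'|\geq10\ell_j$, then $f^{(y)}$ and $f^{(y')}$ are independent. Apply \eqref{stable} twice, from $f$ to these functions and back. The probability that $f$ fails to be $(\ell_j,\epsilon,\delta_{j+1},K_j)$-good at both $y$ and $y'$ is then at most $(p_j+e^{-\ell_j})^2+2e^{-\ell_j}$. Lemma \ref{assemble} now gives
\[
p_{j+1}\leq C_1\big(p_j^2+e^{-\ell_j}\big),
\]
where $C_1\geq1$ depends only on $n$ and $\Lambda$.

By Proposition \ref{qual} with $\nu=3$, we can choose first $\ell_0\geq2+\log(4C_1^2)$ as large as needed, and then $K_0$, so that $p_0\leq1/(2eC_1)$. Since $\ell_j\geq2^j\ell_0$, induction gives $p_j\leq e^{-2^j}/(2C_1)$ for all $j$.

Finally, given a large $\ell$, choose $j$ with $\ell_{j+1}\leq\ell<\ell_{j+2}$, and apply Lemma \ref{assemble} to pass from $\ell_j$ to $\ell$. The number of points of $\Gamma$ is bounded in terms of $n$ and $\Lambda$, and $K_{j+1}\leq K_0\ell^4\leq\ell^5$. So $f$ is $(\ell,\epsilon,\delta_0/2,\ell^5)$-good at $0$, except with probability $O(e^{-2^j})$. This is at most $e^{-\ell^\gamma}$ for any fixed $\gamma<\log2/\log\Lambda$ and all large $\ell$. The induction on $n$ is complete.
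\end{proof}

\section{Setting-up on a polarized manifold}\label{general}

We return to $(M,L,h)$, on which constants may now depend. We assume $(\log k)^2\leq\ell\leq k^{1/100}$ and put $\eta=k^{-1/3}$. Two standard results are used.
\begin{itemize}
\item[$\bullet$] The Bergman density satisfies $\E|s|_h^2=\sum|S_j|_h^2=1+O(1/k)$, uniformly on $M$ \cite{Tian,Zelditch}.
\item[$\bullet$] For large $k$ and every $\dbar$-closed $L^k$-valued $(0,1)$-form $\alpha$, the minimal solution of $\dbar u=\alpha$ satisfies $\|u\|\leq C\|\alpha\|$, where the $L^2$ norms are taken with respect to $k\omega$ \cite{Hormander,Demailly82}.
\end{itemize}

At each $p\in M$ choose holomorphic coordinates $w$ and a frame $e_p$ with potential $\phi_p=|w|^2+O(|w|^3)$, with bounds on all derivatives that are uniform in $p$. We call $z=\sqrt k\,w$ the chart at $p$, and we write $s=F^pe_p^k$ in it. On $B(0,5\ell)$ the function $k\phi_p-|z|^2$ is $O(\eta)$, together with its derivatives of order at most three. So there the metric $k\omega$ is Euclidean up to $O(\eta)$, and its Christoffel symbols are $O(\eta)$.

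In the next lemma we split off a space of peak sections and bound the Bergman density of its orthogonal complement. Such a splitting is used in \cite{Sun} for sections that vanish along a subvariety.

\begin{lem}\label{couple}
For each $p$, the section $s$ can be coupled with a standard Gaussian entire function $f$ on $\C^m$ so that
\[
\E|F^p(z)-f(z)|^2e^{-|z|^2}\leq C\eta\qquad\text{on } B(0,5\ell).
\]
\end{lem}
\begin{proof}
Let $N=\lceil\ell^3\rceil$. On polynomials $P$ of degree at most $N$ use the norm $\|P\|^2=\pi^{-m}\int|P|^2e^{-|z|^2}$. The part of this integral over $|z|\geq k^{1/20}$ is at most $2^{N+m}\exp(-k^{1/10}/2)\|P\|^2$, as one checks on monomials.

Let $\chi$ be a cutoff equal to $1$ for $|z|\leq k^{1/20}$ and supported in $|z|\leq2k^{1/20}$. On its support, the weight and the volume form agree with the flat ones up to factors $1+O(\eta)$. Let $u_P$ be the minimal solution of $\dbar u_P=\dbar(\chi Pe_p^k)$. Then $\|u_P\|\leq k^{-1}\|P\|$, and the linear map
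\[
TP=\chi Pe_p^k-u_P\in H^0(M,L^k)
\]
satisfies $\|TP\|=(1+O(\eta))\|P\|$. So $U=T(T^*T)^{-1/2}$ is an isometry with $\|U-T\|=O(\eta)$. We bound $(U-T)P$ pointwise by the Bergman density. We bound $u_P$, which is holomorphic where $\chi=1$, by the mean value inequality. This gives
\begin{equation}\label{peak}
\|UP/e_p^k-P\|_{B(0,5\ell)}\leq C\eta\|P\|.
\end{equation}

Write $s=s_1+s_2$, where $s_1=\sum_{|\alpha|\leq N}a_\alpha U(z^\alpha/\sqrt{\alpha!})$ and $s_2$ is the independent Gaussian section of the orthogonal complement of the image of $U$. Define $f$ with these $a_\alpha$ and with new independent coefficients for $|\alpha|>N$. Let $f_N$ be its Taylor polynomial of degree $N$. On $B(0,5\ell)$,
\[
\E|f-f_N|^2e^{-|z|^2}\leq(25e\ell^2/N)^N\leq1/k,\qquad
\E|s_1/e_p^k-f_N|^2e^{-|z|^2}\leq C\eta^2,
\]
the second bound by \eqref{peak}. Hence $\E|s_1|_h^2=1+O(\eta)$, and so $\E|s_2|_h^2=\E|s|_h^2-\E|s_1|_h^2=O(\eta)$. The lemma follows.
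\end{proof}

Choose a maximal $\ell/(2\sqrt k)$-separated set of points $p$ in $(M,\omega)$. It has $O(k^m)$ elements. For large $k$, every point of $M$ lies in the ball $B(0,\ell)$ of at least one of these charts, and in the ball $B(0,3\ell)$ of at most $n_2$ of them, where $n_2$ depends only on $m$. Apply Theorem \ref{model} with $n=m$ and $\epsilon=1/(4n_2)$. This fixes the exponent $\gamma$ of Theorem \ref{main1}, and a constant that we call $2\delta$. From now on $\ell$ satisfies \eqref{range}.

By Lemmas \ref{couple} and \ref{sup}, $\|F^p-f\|_{B(0,4\ell)}\leq k^{-1/12}$ and $\|f\|_{B(0,4\ell)}\leq\ell/2$, except with probability $e^{-\ell}$. Now use \eqref{stable} and a union bound over $p$, noting that $\ell^\gamma\geq(\log k)^2$. With probability at least $1-e^{-\ell^\gamma/2}$, for every $p$ in our set,
\begin{equation}\label{event}
F^p\text{ is }(\ell,\epsilon,\delta,\ell^5)\text{-good at }0,\qquad\|F^p\|_{B(0,4\ell)}\leq\ell .
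\end{equation}
By Bertini's theorem $Z_s$ is almost surely smooth. The rest of the argument is deterministic. We fix $s$ satisfying \eqref{event}, so that $\sup_M|s|_h\leq2\ell$.

Let $\psi_p$ be the potentials in \eqref{event}, extended by zero to $M$, and set
\[
t=\ell^{-28},\qquad k\omega_s=k\omega+t\,\frac i2\ddbar\sum_p\psi_p .
\]
Then $|\omega_s-\omega|_\omega\leq Ct\ell^5\leq1/\ell$.

We test curvature on germs of holomorphic curves $c:(\C,0)\to M$. For any K\"ahler metric,
\begin{equation}\label{bochner}
\big(|c'|^2\big)_{\zeta\zb}=|\nabla_\zeta c'|^2-R(c',\overline{c'},c',\overline{c'}).
\end{equation}
Straight lines in normal coordinates have $\nabla_\zeta c'(0)=0$. So a K\"ahler manifold has $H\leq-\kappa$ as soon as all its holomorphic curves satisfy
\begin{equation}\label{criterion}
\big(|c'|^2\big)_{\zeta\zb}(0)\geq\kappa\,|c'(0)|^4 .
\end{equation}
This condition is homogeneous, so we always normalize $|c'(0)|_{k\omega}=1$. Put
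\[
b=|c'|^2_{k\omega},\qquad\lambda=|c'|^2_{k\omega_s},\qquad\mu=|\nabla_\zeta c'(0)|_{k\omega},
\]
where $\nabla$ is the connection of $\omega$. By \eqref{bochner},
\begin{equation}\label{b}
|b_\zeta(0)|\leq\mu,\qquad b_{\zeta\zb}(0)=\mu^2+O(1/k).
\end{equation}
Using the Chern connection of $c^*L^k$, we measure the contact of $c$ with $Z_s$ by
\[
J(c)=\big(|s\circ c|_h+|\nabla_\zeta(s\circ c)|_h+|\nabla^2_\zeta(s\circ c)|_h\big)(0).
\]

\begin{prop}\label{ambient}
For large $k$, every normalized curve satisfies
\begin{itemize}
\item[(a)] $\lambda_{\zeta\zb}(0)\geq\mu^2/2-C\ell^5t$;
\item[(b)] $\lambda_{\zeta\zb}(0)\geq\mu^2/4+t/2$, if $J(c)\leq1/\ell$.
\end{itemize}
\end{prop}
\begin{proof}
Only the charts in which $x_p=c(0)$ lies in $B(0,3\ell)$ contribute, and sums below are over these. In such a chart $v_p=c'(0)$ has length $1+O(\eta)$, and $|c''(0)|\leq2\mu+C\eta$. The chain rule gives
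\[
(\psi_p\circ c)_{\zeta\zeta\zb\zb}(0)=D_{v_p}\psi_p(x_p)+O\big(\ell^5(\eta+\mu+\mu^2)\big).
\]
We have $\lambda=b+t\sum(\psi_p\circ c)_{\zeta\zb}$ and $Ct\ell^5\mu\leq\mu^2/4+C^2t^2\ell^{10}$. The quantities $1/k$, $t\ell^5\eta$ and $t^2\ell^{10}$ are all $o(t)$. So \eqref{b} gives
\begin{equation}\label{lambda}
\lambda_{\zeta\zb}(0)\geq\frac{\mu^2}2+t\sum D_{v_p}\psi_p(x_p)-o(t).
\end{equation}
This proves (a). It also proves (b) when $\mu\geq\ell^{-2}$, since $\ell^5t=\ell^{-23}$.

Now let $\mu<\ell^{-2}$ and $J(c)\leq1/\ell$. Fix a chart, and write $F=F^p$, $x=x_p$. In the frame $e_p^k\exp(\langle z-x,x\rangle+|x|^2/2)$, the section $s$ is represented by $F_x(z-x)$, and the weight is $|z-x|^2+(k\phi_p-|z|^2)$. Along $c$ this weight and its first two $\zeta$-derivatives are $O(\eta)$ at $0$. Hence $g(\zeta)=F_x(c(\zeta)-x)$ satisfies
\[
|g(0)|+|g'(0)|+|g''(0)|\leq CJ(c).
\]
The function $F_x(\zeta v_p)$ has the same $1$-jet as $g$, and its second derivative differs from $g''(0)$ by $dF_x(0)\,c''(0)$. By \eqref{cauchy} and \eqref{event},
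\[
j_F\big(x,v_p/|v_p|\big)\leq C/\ell+C\ell(\mu+\eta)\leq C'/\ell<\delta .
\]
So the inequality in the definition of goodness applies in every chart, and
\[
\sum D_{v_p}\psi_p(x_p)\geq1-n_2\epsilon-O(\eta)\geq2/3 .
\]
Now (b) follows from \eqref{lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A curve in $Z_s$ has $J(c)=0$, so $\lambda_{\zeta\zb}(0)\geq t/2\geq t\lambda(0)^2/4$. By \eqref{criterion}, the restriction of $k\omega_s$ to $Z_s$ has $H\leq-t/4$. Hence the restriction of $\omega_s$ has $H\leq-kt/4\leq-k\ell^{-29}$.
\end{proof}

\section{Calculations near $Z_s$ and on its complement}\label{near}

On the complement we must also treat the curves with $J(c)>1/\ell$. For these we add a function of $\log|s|_h^2$ to the potential, as in the construction of Carlson--Griffiths \cite{CG}. Its second derivative is chosen to decay slowly over a long initial range.

On $M\setminus Z_s$ put
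\[
\sigma=1+\log\frac{4\ell^2}{|s|_h^2}\geq1,\qquad\text{so that }\ \frac i2\ddbar\sigma=k\omega .
\]
Let $\sigma_1=\ell^{28}$ and
\[
W(\sigma)=\ell^6t\,\sigma^{-1/4}(1+\sigma/\sigma_1)^{-7/4}.
\]
From the definition,
\begin{equation}\label{W}
\sigma W\leq1/\ell,\qquad\sigma^2W\leq1/t,\qquad W\leq4t/\ell\quad\text{for }\sigma\geq\sigma_1/100 .
\end{equation}
Let $\Xi''=W$ and $\Xi'(1)=0$, so that $0\leq\Xi'\leq C/\ell$. Define
\[
k\omega_s'=k\omega_s+\frac i2\ddbar\,\Xi(\sigma)=k\omega_s+\Xi'(\sigma)\,k\omega+W(\sigma)\,\frac i2\partial\sigma\wedge\dbar\sigma .
\]
This is a K\"ahler metric with $\omega_s'\geq\omega_s\geq\omega/2$. It is complete, because $\sigma$ is an exhaustion function and $\int^\infty\sqrt W\,d\sigma=\infty$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $c$ be a normalized curve in $M\setminus Z_s$. We write $\sigma$ for $\sigma\circ c$ and evaluate everything at $\zeta=0$. Put $\tilde\lambda=|c'|^2_{k\omega_s'}=\lambda+\Xi(\sigma)_{\zeta\zb}$, and
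\[
\beta=-\frac{W'}W=\frac1{4\sigma}+\frac7{4(\sigma+\sigma_1)},\qquad
X=\frac{|\sigma_\zeta|^2}\sigma,\qquad Y=|\sigma_{\zeta\zeta}-\beta\sigma_\zeta^2| .
\]
We have $\sigma_{\zeta\zb}=b$, $b(0)=1$ and $W''=(\beta^2-\beta')W$. Differentiating four times gives
\[
\Xi(\sigma)_{\zeta\zeta\zb\zb}
=W\Big(Y^2-\beta'|\sigma_\zeta|^4-4\beta|\sigma_\zeta|^2+2+4\operatorname{Re}(\overline{\sigma_\zeta}\,b_\zeta)\Big)+\Xi'\,b_{\zeta\zb}.
\]
Here $-\beta'\geq1/(4\sigma^2)$. By \eqref{b} and \eqref{W},
\[
4W|\sigma_\zeta||b_\zeta|\leq\mu^2/4+16W^2|\sigma_\zeta|^2\leq\mu^2/4+16WX/\ell .
\]
Therefore
\[
\Xi(\sigma)_{\zeta\zeta\zb\zb}\geq W\Big(Y^2+\frac{X^2}4-qX+2\Big)-\frac{\mu^2}4-\frac Ck,\qquad
q=1+\frac{7\sigma}{\sigma+\sigma_1}+\frac{16}\ell .
\]

Put $Q=1+X^2+Y^2$. If $\sigma\leq\sigma_1/100$, then $q\leq1.1$ and the bracket is at least $Q/20$. Otherwise $q\leq9$, the bracket is at least $Q/20-100$, and $W=o(t)$ by \eqref{W}. In both cases
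\begin{equation}\label{total}
\tilde\lambda_{\zeta\zb}\geq\lambda_{\zeta\zb}-\frac{\mu^2}4+\frac{WQ}{20}-o(t).
\end{equation}
We claim that
\begin{equation}\label{claim}
\tilde\lambda_{\zeta\zb}\geq\frac t3+\frac{WX^2}{40}.
\end{equation}
If $J(c)\leq1/\ell$, this follows from \eqref{total} and Proposition \ref{ambient}(b). If $J(c)>1/\ell$, then by Proposition \ref{ambient}(a) it suffices to show that $WQ\geq\ell^{11/2}t$.

For $\sigma\leq\ell$ this is clear, since $W\geq\ell^{23/4}t/2$. Let $\sigma>\ell$. Along the curve, $\nabla_\zeta s=-\sigma_\zeta s$ and $\nabla_\zeta^2s=(\sigma_\zeta^2-\sigma_{\zeta\zeta})s$, while $|s|_h=2\ell e^{(1-\sigma)/2}$. Hence
\[
1/\sigma<J(c)\leq C\sigma^2e^{-\sigma/2}\sqrt Q .
\]
Also $W\geq\sigma^{-24}/4$ in this range. So $WQ\geq C^{-1}\sigma^{-30}e^{\sigma}\geq1$ for large $k$. This proves \eqref{claim}.

Finally $\tilde\lambda\leq2+\sigma WX$, so \eqref{W} gives $\tilde\lambda^2\leq8+2WX^2/t$. Together with \eqref{claim}, this yields $\tilde\lambda_{\zeta\zb}\geq t\tilde\lambda^2/80$. By \eqref{criterion}, the metric $\omega_s'$ has $H\leq-kt/80\leq-k\ell^{-29}$.
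\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take $L=\mathcal O(1)$ with the Fubini--Study metric, $k=d$, $\ell=d^{1/100}$ and $c<\gamma/100$. The Gaussian measure induces the normalized Fubini--Study volume on the projective space of hypersurfaces, and $k\ell^{-29}\geq1$. For $m\geq3$, a smooth hypersurface is simply connected by the Lefschetz theorem. It satisfies $H^0(S^j\Omega^1)=0$ for all $j\geq1$ by a theorem of Sakai \cite{Sakai}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{main1} to the first section, with $\ell=(\log k)^{2/\gamma}$. The exceptional probabilities $e^{-(\log k)^2/2}$ are summable, so the Borel--Cantelli lemma applies. For large $k$ the common zero set is almost surely smooth, by Bertini's theorem. It is a complex submanifold of the first divisor, and holomorphic sectional curvature does not increase on complex submanifolds. We may take $C=58/\gamma$.
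\end{proof}

\end{document}
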